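\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathcal Q}
\newcommand{\M}{\mathcal M}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Rods and plates with arbitrary voids and cracks]{Bending theories for thin nonlinearly elastic rods and plates with arbitrary voids and cracks}
\author{Claude}
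\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the $\Gamma$-limit, in the bending regime, of three-dimensional nonlinearly elastic rods containing voids and cracks of arbitrary geometry. This removes the curvature regularization from a theorem of Friedrich, Kreutz, and Zemas, and it covers Griffith's model of brittle fracture, general cross sections, and anisotropic surface energies. The corresponding result for plates is proved as well. The key tool is a geometric rigidity estimate with optimal scaling for deformations with small jump set, valid in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

The bending theories of thin elastic bodies arise as $\Gamma$-limits of three-dimensional nonlinear elasticity. This was shown for plates by {\sc Friesecke, James}, and {\sc M\"uller} \cite{FJM} and for rods by {\sc Mora} and {\sc M\"uller} \cite{MM}. Both derivations rest on the geometric rigidity estimate of \cite{FJM}, whose constant depends on the domain. Once the body may develop voids or cracks, the domain is itself an unknown and this estimate is no longer at hand. Our goal is to derive the bending theories nevertheless, without restricting or regularizing the voids and cracks.

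Let us review what is known. In linearized elasticity there are Korn inequalities for functions with small jump set in all dimensions \cite{CCF,CCS}, recently also on thin domains \cite{Har}, and there are theories for brittle plates and beams \cite{AT,GG}. In the nonlinear setting, deformations without elastic energy are piecewise rigid \cite{CGP}. A quantitative version was obtained in two dimensions \cite{FS}, and it led to a theory for planar brittle beams \cite{Sch}. To our knowledge, the results in three dimensions all need an additional ingredient: a second gradient in the energy \cite{Fr}, a geometric condition on the voids \cite{SS}, or a penalization of their curvature \cite{FKZ21,FKZ23,FKZ25}.

Our starting point is the work of {\sc Friedrich, Kreutz}, and {\sc Zemas} \cite{FKZ23}. For a rod $\Omega_h=(0,L)\times(-\frac h2,\frac h2)^2$ with deformation $v$ and regular void $E$, they study
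\begin{equation}\label{old}
h^{-4}\int_{\Omega_h\setminus\overline E}W(\nabla v)\,dx+h^{-2}\Ha^2(\partial E\cap\Omega_h)+h^{-2}\kappa_h\int_{\partial E\cap\Omega_h}|\mathbf A|^2\,d\Ha^2,
\end{equation}
where $\mathbf A$ is the second fundamental form of $\partial E$. They find the $\Gamma$-limit under the hypothesis $\kappa_hh^{-52/25}\to\infty$. The limit consists of the bending-torsion energy of \cite{MM} and a term that counts endpoints of voids once, and cracks and kinks twice. Their later result on plates \cite{FKZ25} has the same lower bound on $\kappa_h$. In both papers the curvature term is introduced for technical reasons, and the lack of a rigidity estimate is named as the obstacle to treating three-dimensional fracture.

We show that the curvature term is not needed. The $\Gamma$-limit of \eqref{old} is the same for every $\kappa_h\ge0$, including $\kappa_h=0$. Moreover, voids may be arbitrary sets of finite perimeter and deformations may jump, so that Griffith's model is included. We allow any Lipschitz cross section and any norm as surface density. For plates we obtain the limit found in \cite{SS,FKZ25}, with neither the minimal droplet assumption of \cite{SS} nor the regularization of \cite{FKZ25}.

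These results follow from Theorem \ref{rig}, a nonlinear counterpart of the Korn inequality of {\sc Cagnetti, Chambolle}, and {\sc Scardia} \cite{CCS}. It gives, in any dimension $d$, a rotation $R$ and a set $\omega$ with
\[
\|\nabla v-R\|_{L^p(U\setminus\omega)}\le C\|\dist(\nabla v,SO(d))\|_{L^p(U)},\qquad \Ha^{d-1}(\partial^*\omega)\le C\Ha^{d-1}(J_v).
\]
As in \cite{CCS}, this is informative when the jump set is small. We do not prove a piecewise estimate for large jump sets in the style of \cite{FS}, and none is needed here.

\subsection{Organization of the paper and proof strategy}
Section \ref{s2} contains the model and the results. Section \ref{s3} is the core of the paper. Suppose that $v=\id+u$ and $\nabla v\in SO(d)$, and let $w=\xi\cdot u$ for a unit vector $\xi$. Then $\partial_\xi w=-\frac12|\nabla w|^2$, and the difficulty is to control this quadratic term in the presence of cracks. By Piola's identity, $w$ is harmonic up to an error of the size of the crack. Testing with the truncation of $w$ at height $t$ shows that $\int_{\{|w|<t\}}|\nabla w|^2$ is a small multiple of $t$. Thus $w$ varies by much less than $t$ along most lines in direction $\xi$. If $t$ is comparable to the distance of $v$ from the rigid motions, we find a better rigid motion unless $t$ is bounded by the elastic energy. A Whitney construction then turns this estimate for $v$ into one for $\nabla v$.

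The individual tools are classical. Piola's identity is used in this way in \cite{FJM}, an error of the size of the crack appears in the curl estimate of \cite{CGP}, and testing with truncations comes from equations with measure data \cite{BG}. Recovering an affine map from the edges of a simplex follows \cite{Kohn,CCF}.

Given rigidity, we construct blockwise Sobolev modifications as in \cite{FKZ23}. Compactness is proved in Section \ref{s4} and the lower bound in Section \ref{s5}. There, kinks of rods are handled by a blow-up and \cite{CGP}. The surface bound for plates is reduced to that for rods, an idea from \cite{FKZ25} which we implement by slicing. Recovery sequences are built in Section \ref{s6}. As in \cite{SS}, we first allow cracks and then open them into voids.

\subsection{Notation}
We follow \cite{AFP} for $SBV$, $GSBV$, and sets of finite perimeter. The superscript in $GSBV^p$ and $SBV^p$ means that $\nabla v\in L^p$ and $\Ha^{d-1}(J_v)<\infty$. We write $|E|$ for the Lebesgue measure, $\partial^*E$ for the essential boundary, and $E^0$ for the points of density zero. Domains are bounded, open, and connected. We set $B_r=B(0,r)$ and $T_t(s)=\max\{-t,\min\{s,t\}\}$. A \emph{rigid motion} is an affine map with gradient in $SO(d)$. For a deformation $v$ we put
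\[
f_v=\dist(\nabla v,SO(d)),
\]
extended by zero outside the domain of $v$. The Hardy--Littlewood maximal operator is $\M$. If $\ell$ is affine and $F\subset B(x,r)$ has $|F|\ge\delta r^d$, then
\begin{equation}\label{aff}
\|\ell\|_{L^\infty(B(x,r))}+r|\nabla\ell|\le C_\delta\,|F|^{-1}\int_F|\ell|\,dx.
\end{equation}
We use the following known results on Lipschitz domains $U$.
\begin{itemize}
\item \emph{Geometric rigidity} (\cite{FJM}; see \cite[Theorem 3.1]{Con} for all $1<p<\infty$). For $z\in W^{1,p}(U;\R^d)$ there is a rigid motion $a$ with $\|z-a\|_{W^{1,p}(U)}\le C\|f_z\|_{L^p(U)}$.
\item \emph{Ambrosio's theorem} \cite[Theorems 4.7, 4.8, 4.36]{AFP}. If $(u_n)$ is equi-integrable and $\|\nabla u_n\|_{L^2}+\Ha^{d-1}(J_{u_n})\le C$, then along a subsequence $u_n\to u\in GSBV^2$ in $L^1$ and $\nabla u_n\rightharpoonup\nabla u$ in $L^2$.
\item \emph{Piecewise rigidity} \cite{CGP}. If $u\in SBV^2(U;\R^d)$ and $\nabla u\in SO(d)$ a.e., then $u$ is a rigid motion on each element of a Caccioppoli partition of $U$.
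\end{itemize}

\section{The model and the main results}\label{s2}

\textbf{Model in the reference domain:} Rods correspond to $k=1$ and plates to $k=2$. We write $x=(x',x'')\in\R^k\times\R^{3-k}$ and
\[
\Omega_h=\Sigma\times hS,
\]
where $\Sigma\subset\R^k$ and $S\subset\R^{3-k}$ are Lipschitz domains with $|S|=1$ and $\int_Sx''\,dx''=0$. For rods $\Sigma=(0,L)$, and for plates $S=(-\frac12,\frac12)$.

The class $\A_h$ consists of the pairs $(v,E)$ such that $E\subset\Omega_h$ has finite perimeter, $v\in GSBV^2(\Omega_h;\R^3)\cap L^1$, and $v=\id$ on $E$. The last condition is only a convention. Let
\[
\Gamma(v,E)=(\partial^*E\cap\Omega_h)\cup(J_v\cap E^0),
\]
with unit normal $\nu$ and multiplicity $\vartheta=1$ on the first set and $\vartheta=2$ on the second. Up to an $\Ha^2$-null set, $J_v\subset\Gamma(v,E)$. Given a norm $\varphi$ on $\R^3$, the energy is
\begin{equation}\label{energy}
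\E^h(v,E)=h^{k-5}\int_{\Omega_h\setminus E}W(\nabla v)\,dx+h^{k-3}\int_{\Gamma(v,E)}\vartheta\,\varphi(\nu)\,d\Ha^2.
\end{equation}
As in \cite{FKZ23}, $W\colon\R^{3\times3}\to[0,\infty)$ is continuous and frame indifferent, vanishes on $SO(3)$, is $C^2$ near $SO(3)$, and satisfies $W\ge c\dist^2(\cdot,SO(3))$ with $c>0$. For the upper bound for plates only, we assume as in \cite{FKZ25} that
\begin{equation}\label{growth}
W\le C\dist^2(\cdot,SO(3)).
\end{equation}

Two subclasses are of interest. In $\A_h^{\rm void}$, the set $E$ is open with $C^2$ boundary in $\Omega_h$, and $v\in W^{1,2}(\Omega_h\setminus\overline E;\R^3)$. For $k=1$ and $\varphi=|\cdot|$ this gives \eqref{old} with $\kappa_h=0$. In $\A_h^{\rm crack}$ we require $E=\emptyset$, which gives Griffith's energy with surface density $2\varphi$.

\textbf{Rescaling of the model:} On $\Omega=\Sigma\times S$ we associate to $(v_h,E_h)\in\A_h$
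\[
y_h(x)=v_h(x',hx''),\quad V_h=\{x\colon(x',hx'')\in E_h\},\quad\nabla_hy_h=(\nabla'y_h\,|\,h^{-1}\nabla''y_h).
\]

\textbf{Limiting model:} The class $\A$ consists of the triples $(y,R,D)$ such that $D\subset\Sigma$ has finite perimeter, $y\in GSBV^2(\Sigma;\R^3)\cap L^1$, $R\in SBV^2(\Sigma;SO(3))$, and
\[
\partial_jy=Re_j\ \text{ for }j\le k,\qquad y(x')=(x',0)\text{ and }R=\Id\ \text{ on }D.
\]
Let $\Gamma_0=(\partial^*D\cap\Sigma)\cup((J_y\cup J_R)\cap D^0)$, again with multiplicities $1$ and $2$. Set $\Q_3(G)=D^2W(\Id)[G,G]$. For skew-symmetric $A_1,\dots,A_k$ and $\nu\in\R^k$, define
\begin{align*}
\Q_2(A_1,\dots,A_k)&=\min_{g\in W^{1,2}(S;\R^3)}\int_S\Q_3\big(A_1(0,x'')\,|\cdots|\,A_k(0,x'')\,|\,\nabla''g\big)\,dx'',\\
\varphi_0(\nu)&=\min_{n\in\R^{3-k}}\varphi(\nu,n).
\end{align*}
With $R^T\nabla R=(R^T\partial_jR)_{j\le k}$, the limiting energy is
\begin{equation}\label{limit}
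\E^0(y,R,D)=\frac12\int_{\Sigma\setminus D}\Q_2(R^T\nabla R)\,dx'+\int_{\Gamma_0}\vartheta\,\varphi_0(\nu)\,d\Ha^{k-1}.
\end{equation}
The first term is the energy of \cite{MM} for $k=1$ and Kirchhoff's energy \cite{FJM} for $k=2$. We write $(v_h,E_h)\overset{\tau}{\to}(y,R,D)$ if
\[
\chi_{V_h}\to\chi_{D\times S}\ \text{ and }\ y_h\to y\ \text{ in }L^1(\Omega),\qquad\nabla_hy_h\to R\ \text{ in }L^2(\Omega).
\]
Here and below, $h$ runs through an arbitrary sequence tending to zero.

\textbf{Main results:}

\begin{theorem}[Rigidity for small jump sets]\label{rig}
Let $d\ge2$, $1<p<\infty$, and let $U\subset\R^d$ be a Lipschitz domain. For every $v\in GSBV^p(U;\R^d)$ there are a set $\omega\subset U$ of finite perimeter and $z\in W^{1,p}(U;\R^d)$ such that $z=v$ in $U\setminus\omega$,
\begin{equation}\label{rig1}
\Ha^{d-1}(\partial^*\omega)+|\omega|^{\frac{d-1}d}\le C\Ha^{d-1}(J_v),\qquad f_z\le C\M f_v\ \text{ a.e. in }U,
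\end{equation}
with $C=C(U)$. Moreover, there is a rigid motion $a$ with
\begin{equation}\label{rig2}
\|z-a\|_{W^{1,p}(U)}\le C(U,p)\,\|\dist(\nabla v,SO(d))\|_{L^p(U)}.
\end{equation}
\end{theorem}

\begin{theorem}[Compactness]\label{comp}
Let $(v_h,E_h)\in\A_h$ satisfy $\sup_h\E^h(v_h,E_h)<\infty$, and let $(y_h)$ be equi-integrable. Then a subsequence $\tau$-converges to an element of $\A$.
\end{theorem}

Since the energy does not control translations, some hypothesis on $(y_h)$ is necessary.

\begin{theorem}[$\Gamma$-convergence]\label{gamma}
Let $(y,R,D)\in\A$.

{\rm(i)} If $(v_h,E_h)\in\A_h$ and $(v_h,E_h)\overset{\tau}{\to}(y,R,D)$, then
\[
\liminf_{h\to0}\E^h(v_h,E_h)\ge\E^0(y,R,D).
\]

{\rm(ii)} If $k=2$, assume \eqref{growth}. There are $(v_h,E_h)\in\A_h^{\rm void}$ that $\tau$-converge to $(y,R,D)$ and satisfy
\[
\limsup_{h\to0}\E^h(v_h,E_h)\le\E^0(y,R,D).
\]
For $k=1$, the sets $\partial E_h\cap\Omega_h$ can be taken to be finite unions of planar cuts. If $D=\emptyset$, there is also such a sequence in $\A_h^{\rm crack}$.
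\end{theorem}

The curvature term is nonnegative and vanishes on planar cuts. Hence we obtain the following.

\begin{corollary}
For $k=1$ and any $\kappa_h\ge0$, the functionals $\E^h+h^{-2}\kappa_h\int_{\partial E\cap\Omega_h}|\mathbf A|^2\,d\Ha^2$ on $\A_h^{\rm void}$ $\Gamma(\tau)$-converge to $\E^0$. For $k=2$ and under \eqref{growth}, the functionals $\E^h$ on $\A_h^{\rm void}$ do so. In both cases, the Griffith energies on $\A_h^{\rm crack}$ $\Gamma(\tau)$-converge to $\E^0(\cdot,\cdot,\emptyset)$.
\end{corollary}

\begin{remark}[Comparison with earlier results]\label{rem}
(i) In \cite{FKZ23} the constraint $\|v\|_\infty\le M$ is imposed, with $M$ large. For $k=1$ and $M>L$ it can be added to $\A_h$ and $\A$ in all statements; see the end of Section \ref{s6}. The convergence used there is weaker than $\tau$, but the two agree on sequences of bounded energy by Theorem \ref{comp}. Thus \cite[Theorems 2.1 and 2.3]{FKZ23} hold for all $\kappa_h\ge0$.

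(ii) The density $\varphi_0$, which appears for plates in \cite{SS}, reflects that a tilted cut may be cheaper than a straight one. For rods it replaces the factor $\varphi(e_1)$ suggested in \cite[Remark 2.4(i)]{FKZ23}. For instance, $\varphi(\nu)=|\nu_1-\nu_2|+\frac12|\nu|$ has $\varphi(e_1)=\frac32$ and $\varphi_0(1)\le\varphi(1,1,0)<1$.
\end{remark}

\section{Rigidity and blockwise Sobolev modification}\label{s3}

Sequences of bounded energy satisfy
\begin{equation}\label{bound}
h^{k-5}\int_{\Omega_h}f_{v_h}^2\,dx+h^{k-3}\Ha^2(\Gamma(v_h,E_h))\le C.
\end{equation}
This section proves Theorem \ref{rig} and the following consequence.

\begin{proposition}[Blockwise Sobolev modification]\label{block}
Assume \eqref{bound}. There are open polyhedral sets $\Sigma_h\subset\Sigma$ and maps $w_h\in W^{1,2}(\Sigma_h\times S;\R^3)$, $R_h\in W^{1,2}(\Sigma_h;\R^{3\times3})$, and $\bar R_h\colon\Sigma_h\to SO(3)$ such that
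\begin{itemize}
\item[(i)] $|\Sigma\setminus\Sigma_h|+|\{w_h\ne y_h\}|\le Ch$ and $\Ha^{k-1}(\partial\Sigma_h)\le C$;
\item[(ii)] $\|\nabla_hw_h-\bar R_h\|_{L^2(\Sigma_h\times S)}+\|R_h-\bar R_h\|_{L^2(\Sigma_h)}\le Ch$;
\item[(iii)] $\|R_h\|_{L^\infty(\Sigma_h)}+\|\nabla R_h\|_{L^2(\Sigma_h)}\le C$.
\end{itemize}
\end{proposition}

\subsection{An estimate for Lipschitz maps}
In the next lemma, the function $\psi$ cuts out a region in which nothing is known about the strain.

\begin{lemma}\label{lip}
Let $K\ge1$ and $0<\theta\le|B_1|/4$. There are $\eta_1,C>0$, depending only on $d,K,\theta$, with the following property. Let $v\colon B_2\to\R^d$ be $K$-Lipschitz, let $\psi\in W^{1,1}(B_2;[0,1])$, and suppose that
\[
|\{\psi>0\}|+\int_{B_2}|\nabla\psi|\,dx\le\eta_1.
\]
Put $\eps=\int_{B_2}(1-\psi)f_v\,dx$. Then there is a rigid motion $a$ with
\[
|B_1\cap\{|v-a|>C\eps\}|\le\theta.
\]
\end{lemma}

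\begin{proof}
We fix $\eta_1\le1$ at the end. If $\eps\ge\eta_1$, take $a(x)=x+v(0)$ and $C=(K+1)/\eta_1$. From now on $\eps<\eta_1$, and constants do not depend on $\eta_1$. Let $\beta\ge0$ be the least number such that
\[
|B_1\cap\{|v-a|>\beta\}|\le\theta\quad\text{for some rigid motion }a.
\]
The minimum exists because the rigid motions of a minimizing sequence are bounded. We must show that $\beta\le C\eps$, and may assume $\beta>0$.

Set $\delta=\sqrt{\eta_1}$. Since $f_v$ is bounded, $\int_{B_2}f_v^2\le C\delta^2$. So there is a rigid motion $a_0$ with $\|v-a_0\|_{W^{1,2}(B_2)}\le C\delta$. Chebyshev's inequality gives $\beta\le C\delta$, and then \eqref{aff} gives $|\nabla a-\nabla a_0|\le C\delta$ for the optimal $a$. Replacing $v$ by $a^{-1}\circ v$, we may assume $a=\id$. With $u=v-\id$ and $F=B_1\cap\{|u|\le\beta\}$, we have
\begin{equation}\label{apriori}
\beta+\|\nabla u\|_{L^2(B_2)}\le C\delta,\qquad|F|\ge\tfrac12|B_1|.
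\end{equation}

\emph{Step 1: Directional variation.} Let $t=2\beta$. For a unit vector $\xi$, put $w=\xi\cdot u$ and $g_\xi=(1-\psi)T_t(w)$. We claim that
\begin{equation}\label{var}
\int_{B_1}|\partial_\xi g_\xi|\,dx\le C(\eps+\delta\beta).
\end{equation}
The bounded field $X=(\cof\nabla v)^T\xi-\xi$ is divergence free by Piola's identity. Since $\nabla w=(\nabla v)^T\xi-\xi$, $|\nabla v|\le C$, and $\cof Q=Q$ for $Q\in SO(d)$, we have
\[
|X-\nabla w|\le Cf_v,\qquad|X|\le C|\nabla u|\le C.
\]
Fix $\zeta_0\in C_c^\infty(B_2;[0,1])$ with $\zeta_0=1$ on $B_1$, and let $\zeta=\zeta_0(1-\psi)$. Testing $\operatorname{div}X=0$ with $\zeta T_t(w)\in W_0^{1,1}(B_2)$ yields
\begin{align*}
\int\zeta|\nabla T_t(w)|^2&\le\int\zeta X\cdot\nabla T_t(w)+C\eps=-\int T_t(w)X\cdot\nabla\zeta+C\eps\\
&\le Ct\big(\|\nabla u\|_{L^1}+\|\nabla\psi\|_{L^1}\big)+C\eps\le C(\eps+\delta\beta).
\end{align*}
On the other hand,
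\[
\big|2\partial_\xi w+|\nabla w|^2\big|=\big||(\nabla v)^T\xi|^2-1\big|\le Cf_v.
\]
Hence $|\partial_\xi T_t(w)|\le\frac12|\nabla T_t(w)|^2+Cf_v$ a.e. Multiply by $1-\psi$ and integrate over $B_1$. As $t\|\nabla\psi\|_{L^1}\le2\delta\beta$, we obtain \eqref{var}.

\emph{Step 2: Good pairs of points.} For distinct $x,\bar x\in B_1$ let $\Delta(x,\bar x)=|g_\xi(\bar x)-g_\xi(x)|$, where $\xi=(\bar x-x)/|\bar x-x|$. Writing $\bar x-x$ in polar coordinates and using \eqref{var}, we get
\[
\int_{B_1}\int_{B_1}\Delta\,dx\,d\bar x\le C_1(\eps+\delta\beta).
\]
Let $\sigma=\sigma(d,\theta)>0$ be chosen below, and set $\gamma=C_1(\eps+\delta\beta)/\sigma$. We will show that
\begin{equation}\label{absorb}
\beta\le C(\gamma+\beta^2).
\end{equation}
This is clear if $\gamma\ge\beta$, so let $\gamma<\beta$. Let $Z$ be the set of pairs for which $\Delta(x,\bar x)>\gamma$, $\psi(x)>0$, or $\psi(\bar x)>0$. Then $|Z|\le2\sigma$ if $\eta_1$ is small.

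Suppose that $x\in F$ and $(x,\bar x)\notin Z$. Then $|T_t(\xi\cdot u(\bar x))|\le\beta+\gamma<t$, so the truncation is inactive at both points. Therefore
\begin{equation}\label{pair}
|(u(\bar x)-u(x))\cdot(\bar x-x)|\le2\gamma.
\end{equation}

\emph{Step 3: A better rigid motion.} Put $Z_x=\{\bar x\colon(x,\bar x)\in Z\}$. We choose $x_0,\dots,x_d\in F$ such that
\begin{itemize}
\item they span a simplex of volume at least $c_0=c_0(d)>0$;
\item $(x_i,x_j)\notin Z$ for $i\ne j$;
\item $|Z_{x_i}|\le\theta/(d+1)$ for all $i$.
\end{itemize}
Such points exist. Indeed, $|F^{d+1}|\ge(|B_1|/2)^{d+1}$, and the first condition excludes at most half this measure if $c_0$ is small. The other two exclude a set of measure at most $C(d)\sigma(1+\theta^{-1})$, which determines our choice of $\sigma$.

Let $\ell$ be the affine map with $\ell(x_i)=u(x_i)$. Then $|\nabla\ell|\le C\beta$. By \eqref{pair} on the edges of the simplex and polarization, $|\operatorname{sym}\nabla\ell|\le C\gamma$. For $x\in B_1\setminus\bigcup_iZ_{x_i}$ and every $i$, we deduce from \eqref{pair} that
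\[
|(u(x)-\ell(x))\cdot(x-x_i)|\le2\gamma+|(x-x_i)\cdot\nabla\ell\,(x-x_i)|\le C\gamma.
\]
Subtraction gives $|(u(x)-\ell(x))\cdot(x_i-x_0)|\le C\gamma$ for all $i$, and hence $|u(x)-\ell(x)|\le C\gamma$. On $B_1$, the map $\id+\ell$ differs from the rigid motion $x\mapsto\exp(\operatorname{skew}\nabla\ell)x+\ell(0)$ by at most $C(\gamma+\beta^2)$. Since $|\bigcup_iZ_{x_i}|\le\theta$, the minimality of $\beta$ proves \eqref{absorb}.

By \eqref{absorb} and \eqref{apriori}, $\beta\le C(\eps+\delta\beta)$. We conclude by choosing $\eta_1$ so small that $C\delta\le\frac12$.
\end{proof}

\subsection{Local estimates for maps with jumps}
Let $\mu=\Ha^{d-1}|_{J_v}$, viewed as a measure on $\R^d$. We need two elementary facts.

First, let $\eta>0$. Vitali's covering lemma provides countably many balls $B(x_i,r_i)$ such that
\begin{equation}\label{vitali}
\sum_ir_i^{d-1}\le5^{d-1}\eta^{-1}\mu(\R^d),
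\end{equation}
and whose union $O_\eta$ contains every ball $B(x,r)$ with $\mu(B(x,r))>\eta r^{d-1}$.

Second, let $c_B$ be a componentwise median of $v$ on a ball $B$ of radius $r$ in its domain. The Poincar\'e inequality in $BV$, applied to the truncated components of $v-c_B$, gives
\begin{equation}\label{wp}
|B\cap\{|v-c_B|\ge t\}|\le C(d)\,r\Big(t^{-1}\int_B|\nabla v|\,dx+\mu(B)\Big)\quad\text{for all }t>0.
\end{equation}

\begin{lemma}\label{int}
For every $\theta>0$ there are $\eta_2,C>0$, depending only on $d$ and $\theta$, such that the following holds. If $v\in GSBV^p(B_{10};\R^d)$ and $\Ha^{d-1}(J_v)\le\eta_2$, then there is a rigid motion $a$ with
\[
|B_1\cap\{|v-a|>C\eps\}|\le\theta,\qquad\text{where }\eps=\int_{B_{10}}f_v\,dx.
\]
\end{lemma}

\begin{proof}
We may assume $\theta\le|B_1|/4$. If $\eps>\eta_2$, apply \eqref{wp} on $B_1$ with $t$ a large multiple of $(1+\eps)/\theta$. For small $\eta_2$ this gives the claim with $a(x)=x+c_{B_1}$. So let $\eps\le\eta_2$.

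Let $\eta_0=\eta_0(d)$ be small. Denote by $G$ the set of points $x\in B_2\setminus O_{\eta_0}$ at which $v$ is approximately continuous and $\M f_v(x)\le1$. For $x\in G$ and $B=B(x,r)$ with $r\le8$, \eqref{wp} gives
\[
|B\cap\{|v-c_B|\ge Cr\}|\le2^{-d-2}|B|,\qquad C=C(d).
\]
Thus $|c_{B(x,r)}-c_{B(\bar x,r/2)}|\le Cr$ whenever $x,\bar x\in G$ and $B(\bar x,r/2)\subset B(x,r)$. Taking $\bar x=x$ and summing over dyadic radii yields $|v(x)-c_{B(x,r)}|\le Cr$. Taking $r=2|x-\bar x|$ then shows that $v|_G$ is Lipschitz. Extend it to a $K(d)$-Lipschitz map $\hat v$ on $B_2$.

For the balls forming $O_{\eta_0}$, let $\psi_i$ be cut-off functions equal to $1$ on $B(x_i,r_i)$ and to $0$ outside $B(x_i,2r_i)$, with $|\nabla\psi_i|\le1/r_i$. Set $\psi=\min\{1,\sum_i\psi_i\}$. By \eqref{vitali},
\[
|\{\psi>0\}|+\|\nabla\psi\|_{L^1}\le C\eta_2.
\]
Since $\nabla\hat v=\nabla v$ a.e.\ on $G$, the weak $L^1$ estimate for $\M$ gives
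\[
\int_{B_2}(1-\psi)f_{\hat v}\,dx\le\eps+C|\{\M f_v>1\}|\le C\eps,\qquad|B_2\setminus G|\le C(\eta_2+\eps)\le C\eta_2.
\]
For small $\eta_2$, Lemma \ref{lip} applied to $\hat v$ with $\theta/2$ concludes the proof.
\end{proof}

\begin{lemma}\label{bdry}
Let $U$ be a Lipschitz domain and $\theta>0$. There are $\Lambda\ge2$ and $\eta_3,C>0$, depending only on $U$ and $\theta$, such that the following holds. Let $v\in GSBV^p(U;\R^d)$, $x\in U$, $0<r\le10\diam U$, and $\mu(B(x,\Lambda r))\le\eta_3r^{d-1}$. Then there is a rigid motion $a$ with
\[
|v-a|\le Cr^{1-d}\int_{B(x,\Lambda r)}f_v
\]
on $U\cap B(x,r)$, outside a set of measure at most $\theta r^d$.
\end{lemma}

\begin{proof}
There are $s\in(0,1)$, $N$, and $\Lambda$, depending only on $U$ and $\theta$, and points $x_1,\dots,x_n$ with $n\le N$, such that
\[
|x_{i+1}-x_i|\le sr,\qquad B(x_i,10sr)\subset U\cap B(x,\Lambda r),
\]
and the balls $B(x_i,sr)$ cover $U\cap B(x,r)$ up to measure $\theta r^d/2$. Indeed, for small $r$, the set $U\cap B(x,r)$ lies in a subset of $U\cap B(x,\Lambda r)$ that is a uniformly bi-Lipschitz image of a cube of side $r$. One runs through a fine grid in a slightly smaller cube. For $r$ bounded below, one uses a large connected compact subset of $U$ instead.

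Apply Lemma \ref{int}, rescaled, on each $B(x_i,10sr)$, with parameter $\min\{\theta/(2N),2^{-d-2}|B_1|\}$. This is possible if $\eta_3=\eta_2s^{d-1}$, and it gives rigid motions $a_i$. Consecutive balls $B(x_i,sr)$ share a ball of radius $sr/2$, and at least half of it avoids both exceptional sets. By \eqref{aff}, $|a_{i+1}-a_i|\le Cr^{1-d}\int_{B(x,\Lambda r)}f_v$ on $B(x,\Lambda r)$. Hence $a=a_1$ has the required property.
\end{proof}

\subsection{Proof of the rigidity estimate}

\begin{proof}[Proof of Theorem \ref{rig}]
Choose $c_U>0$ with $|U\cap B(x,r)|\ge c_Ur^d$ for all $x\in U$ and $r\le10\diam U$. We use Lemma \ref{bdry} with $\theta=10^{-d}c_U/4$. We may assume that $\mu(U)$ is smaller than a constant depending on $U$, since otherwise $\omega=U$ and $z=\id$ will do.

Let $O=O_\eta$ with $\eta=\eta_3\Lambda^{1-d}$, and set $\omega=U\cap O$. The bounds on $\omega$ follow from \eqref{vitali} and $\Ha^{d-1}(\partial(U\cap B(x_i,r_i)))\le Cr_i^{d-1}$. Put $\rho=\dist(\cdot,\R^d\setminus O)$. Then $\rho\le C|O|^{1/d}\le\diam U$.

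\emph{Step 1: Rigid motions at all scales.} Call $(x,r)$ \emph{admissible} if $x\in U$, $r>0$, and $\rho(x)\le r\le10\diam U$. In this case $B(x,\Lambda r)\not\subset O$, so $\mu(B(x,\Lambda r))\le\eta_3r^{d-1}$. Lemma \ref{bdry} thus provides a rigid motion $a_{x,r}$.

Suppose that $(x,r)$ and $(\bar x,\bar r)$ are admissible, $B(\bar x,\bar r)\subset B(x,r)$, and $\bar r\ge r/10$. By the choice of $\theta$, at least half of $U\cap B(\bar x,\bar r)$ avoids both exceptional sets. Hence \eqref{aff} gives
\begin{equation}\label{compare}
\|a_{x,r}-a_{\bar x,\bar r}\|_{L^\infty(B(x,r))}+r|\nabla a_{x,r}-\nabla a_{\bar x,\bar r}|\le Cr\inf_{B(x,r)}\M f_v.
\end{equation}

\emph{Step 2: Definition of $z$.} Let $(\phi_j)$ be a Whitney partition of unity on $O$. Its supports have bounded overlap, $|\nabla\phi_j|\le C/\rho$, and $\diam\supp\phi_j\le\rho/10$ on $\supp\phi_j$. Whenever $\supp\phi_j$ meets $U$, pick a point $p_j$ in the intersection and put $a_j=a_{p_j,\rho(p_j)}$. Define
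\[
z=v\ \text{ in }U\setminus O,\qquad z=\sum_j\phi_ja_j\ \text{ in }U\cap O.
\]
Fix $x\in U\cap O$, and write $\rho=\rho(x)$ and $a=a_{x,4\rho}$. If $\supp\phi_j$ meets $U\cap B(x,\rho/2)$, then $\rho(p_j)\ge\frac25\rho$ and $B(p_j,\rho(p_j))\subset B(x,4\rho)$. So \eqref{compare} applies to $a$ and $a_j$. The sum of $\phi_j(a_j-a)$ over these $j$ is defined on the whole ball $B(x,\rho/2)$, and it equals $z-a$ on its intersection with $U$. We conclude that
\begin{equation}\label{near}
|z-a|\le C\rho\,\M f_v(x),\qquad\operatorname{Lip}(z-a)\le C\M f_v(x)\qquad\text{on }U\cap B(x,\rho/2).
\end{equation}
In particular, $f_z\le C\M f_v$ in $U\cap O$.

\emph{Step 3: Sobolev regularity.} For a.e.\ $x\in U$ and all $r$ such that $(x,r)$ is admissible, we have
\begin{equation}\label{tele}
|z(x)-a_{x,r}(x)|\le Cr\,\M f_v(x).
\end{equation}
For $x\in O$, this follows from \eqref{near} by summing \eqref{compare} over dyadic radii. For $x\notin O$, all small radii are admissible. If $v$ is approximately continuous at $x$ and $\M f_v(x)<\infty$, then $a_{x,r}(x)\to v(x)$ as $r\to0$, and the same summation applies.

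Take two such points $x\ne\bar x$ and let $r=|x-\bar x|$. We claim that
\begin{equation}\label{haj}
|z(x)-z(\bar x)|\le|x-\bar x|\big(1+C\M f_v(x)+C\M f_v(\bar x)\big).
\end{equation}
If $r<\rho(x)/2$, this follows from \eqref{near}. Otherwise $(x,4r)$ and $(\bar x,3r)$ are admissible, and we combine \eqref{tele} at both points with \eqref{compare}.

Since $\M f_v\in L^p$, \eqref{haj} implies $z\in W^{1,p}(U;\R^d)$, see \cite{Haj}. By locality of approximate gradients, $\nabla z=\nabla v$ a.e.\ in $U\setminus O$. This completes the proof of \eqref{rig1}. Finally, \eqref{rig2} follows from geometric rigidity for $z$ and the boundedness of $\M$ on $L^p$.
\end{proof}

\subsection{Construction of the blockwise modifications}\label{constr}

\begin{proof}[Proof of Proposition \ref{block}]
For $i\in\mathbb Z^k$ let
\[
q_i=hi+h[-\tfrac12,\tfrac12)^k,\qquad q_i^*=hi+h(-2,2)^k,\qquad P_i=q_i^*\times hS.
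\]
Write $j\sim i$ if $|j-i|_\infty\le1$. Fix a small $\eta>0$. Call $i$ \emph{good} if $q_i^*\subset\Sigma$ and $\Ha^2(J_{v_h}\cap P_i)\le\eta h^2$. By \eqref{bound} and the regularity of $\partial\Sigma$, at most $C(\eta)h^{1-k}$ indices with $q_i^*\cap\Sigma\ne\emptyset$ are not good. Let $\Sigma_h$ be the interior of the union of those $q_i$ for which all $j\sim i$ are good. Then $\Sigma_h$ satisfies the bounds in (i).

For good $i$, set $\eps_i=\int_{P_i}f_{v_h}^2$, so that $\sum_i\eps_i\le Ch^{5-k}$. Apply Theorem \ref{rig} on $(-2,2)^k\times S$ and rescale. This gives sets $\omega_i$, Sobolev maps $z_i$ with $z_i=v_h$ on $P_i\setminus\omega_i$, and rigid motions $a_i$ with gradients $R_i$, such that
\begin{equation}\label{cell}
\begin{gathered}
\int_{P_i}\big(h^{-2}|z_i-a_i|^2+|\nabla z_i-R_i|^2\big)\,dx\le C\eps_i,\\
|\omega_i|\le C\eta^{1/2}h\,\Ha^2(J_{v_h}\cap P_i)\le C\eta^{3/2}h^3.
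\end{gathered}
\end{equation}
The constants in \eqref{cell} do not depend on $\eta$. For small $\eta$ and good $j\sim i$, the set $(P_i\cap P_j)\setminus(\omega_i\cup\omega_j)$ has measure at least $h^3$. By \eqref{aff},
\begin{equation}\label{neigh}
h^{-2}\|a_i-a_j\|_{L^\infty(P_i)}^2+|R_i-R_j|^2\le Ch^{-3}(\eps_i+\eps_j).
\end{equation}
Let $(\phi_i)$ be a Lipschitz partition of unity on $\R^k$, with $\phi_i=0$ outside $hi+h(-1,1)^k$ and $|\nabla\phi_i|\le C/h$. On $\Sigma_h\times hS$ and on $\Sigma_h$, respectively, define
\[
w=\sum_j\phi_jz_j,\qquad R_h=\sum_j\phi_jR_j,\qquad\bar R_h=\sum_j\chi_{q_j}R_j,
\]
and put $w_h(x)=w(x',hx'')$. For each cube $q_i$ of $\Sigma_h$ we have $w-a_i=\sum_{j\sim i}\phi_j(z_j-a_i)$ on $q_i\times hS$. Hence \eqref{cell} and \eqref{neigh} give
\[
\int_{q_i\times hS}|\nabla w-R_i|^2\,dx+h^3\sup_{q_i}\big(|R_h-R_i|^2+h^2|\nabla R_h|^2\big)\le C\sum_{j\sim i}\eps_j.
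\]
Summation yields (ii) and (iii). Finally, $|\{w_h\ne y_h\}|\le h^{k-3}\sum_i|\omega_i|\le Ch$.
\end{proof}

\section{Compactness}\label{s4}

\begin{proof}[Proof of Theorem \ref{comp}]
We use only \eqref{bound} and the equi-integrability. By Proposition \ref{block}, Ambrosio's theorem applies to the bounded sequence $\chi_{\Sigma_h}R_h$. Along a subsequence,
\begin{equation}\label{Rconv}
\chi_{\Sigma_h}R_h\to R,\quad\chi_{\Sigma_h}\bar R_h\to R,\quad\chi_{\Sigma_h}\nabla R_h\rightharpoonup\nabla R\qquad\text{in }L^2(\Sigma),
\end{equation}
with $R\in SBV^2(\Sigma;SO(3))$. Since $\nabla_hy_h=\nabla_hw_h$ a.e.\ on $\{y_h=w_h\}$, we get $\nabla_hy_h\to R$ in measure. The convergence is strong in $L^2(\Omega)$, because $\|\dist(\nabla_hy_h,SO(3))\|_{L^2(\Omega)}\le Ch$.

A change of variables in \eqref{bound} gives
\[
\int_{J_{y_h}\cup(\partial^*V_h\cap\Omega)}|(\nu',h^{-1}\nu'')|\,d\Ha^2\le C.
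\]
Passing to a further subsequence, $\chi_{V_h}\to\chi_V$ in $L^1$ for a set $V$ of finite perimeter. Also $y_h\to y\in GSBV^2(\Omega;\R^3)$ in $L^1$, with $\nabla y_h\rightharpoonup\nabla y$. For each $t$, the distributional derivatives in $x''$ of $\chi_{V_h}$ and of $T_t(y_h\cdot e_j)$ have total variation $O(h)$. As $S$ is connected, $V=D\times S$ and $y=y(x')$. Moreover, $\partial_jy=Re_j$ for $j\le k$. The conditions on $D$ follow from $y_h(x)=(x',hx'')$ and $\nabla_hy_h=\Id$ a.e.\ on $V_h$.
\end{proof}

\section{The $\Gamma$-liminf inequality}\label{s5}

To prove Theorem \ref{gamma}(i), we may assume that the energies are bounded. Throughout this section, $(v_h,E_h)$ satisfies \eqref{bound} and $\tau$-converges to $(y,R,D)$. Then \eqref{Rconv} holds, for any small $\eta$ used in Subsection \ref{constr}. We write $\Gamma_h=\Gamma(v_h,E_h)$ and treat the two parts of the energy separately.

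\begin{lemma}[Elastic energy]\label{bulk}
We have
\[
\liminf_{h\to0}h^{-2}\int_\Omega W(\nabla_hy_h)\,dx\ge\frac12\int_\Sigma\Q_2(R^T\nabla R)\,dx'.
\]
\end{lemma}

\begin{proof}
We adapt \cite{FJM,MM}. Let $\langle\cdot\rangle$ denote the mean over $S$. On $\Sigma_h\times S$ define
\begin{gather*}
G_h=h^{-1}(\bar R_h^T\nabla_hw_h-\Id),\qquad H_h=h^{-1}(\nabla_hw_h-R_h),\\
b_h=h^{-2}\big(w_h-\langle w_h\rangle-hR_h(0,x'')\big),
\end{gather*}
and extend these functions by zero. Pass to a subsequence that realizes the lower limit and along which $G_h\rightharpoonup G$ and $H_h\rightharpoonup H$ in $L^2(\Omega)$. Denoting by $H_h''$ the last $3-k$ columns of $H_h$, we have on $\Sigma_h\times S$
\[
\langle b_h\rangle=0,\qquad\nabla''b_h=H_h'',\qquad h\partial_jb_h=(H_h-\langle H_h\rangle)e_j-\partial_jR_h(0,x'')\quad(j\le k).
\]
By Poincar\'e's inequality on $S$, we may assume $b_h\rightharpoonup b$ in $L^2(\Sigma;W^{1,2}(S))$, with $\nabla''b=H''$.

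The maps $hb_h$ tend to zero in $L^2$ and have bounded approximate gradients in $L^2$. Their jump sets lie in $\partial\Sigma_h\times S$. By Ambrosio's theorem, $h\nabla b_h\rightharpoonup0$. Therefore $(H-\langle H\rangle)e_j=\partial_jR(0,x'')$ for $j\le k$. Since $G_h-\langle G_h\rangle=\bar R_h^T(H_h-\langle H_h\rangle)$ on $\Sigma_h\times S$, we obtain
\[
G-\langle G\rangle=\big(R^T\partial_1R(0,x'')\,|\cdots|\,R^T\partial_kR(0,x'')\,|\,\nabla''g\big),\qquad g=R^T(b-\langle H''\rangle x'').
\]
It follows that $\int_S\Q_3(G)\ge\int_S\Q_3(G-\langle G\rangle)\ge\Q_2(R^T\nabla R)$ a.e.\ in $\Sigma$.

Let $\Theta_h\subset\Sigma_h\times S$ be the set where $w_h=y_h$ and $|G_h|\le h^{-1/2}$. Then $|\Omega\setminus\Theta_h|\to0$, so $\chi_{\Theta_h}G_h\rightharpoonup G$. Frame indifference and Taylor's formula give
\[
h^{-2}\int_\Omega W(\nabla_hy_h)\ge h^{-2}\int_{\Theta_h}W(\Id+hG_h)\ge\frac12\int_\Omega\Q_3(\chi_{\Theta_h}G_h)-o(1).
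\]
The claim follows from the convexity of $\Q_3$.
\end{proof}

For the surface energy of rods, we show that a kink cannot form as long as a positive fraction of the longitudinal fibers is unbroken.

\begin{lemma}[No kinks across unbroken fibers]\label{kink}
Let $k=1$, $K\in\mathbb N$, and $\sigma>0$. Set $P=(-2,K+2)\times S$, $P^-=(-2,2)\times S$, and $P^+=P^-+Ke_1$. Let $u_n\in GSBV^2(P;\R^3)$ satisfy $\|f_{u_n}\|_{L^2}\to0$ and $\Ha^2(J_{u_n})\le C$. Suppose that:
\begin{itemize}
\item[(a)] $u_n(\cdot,x'')\in W^{1,2}(-2,K+2)$ for all $x''$ in a set $F_n\subset S$ with $|F_n|\ge\sigma$;
\item[(b)] $\|u_n-a_n^\pm\|_{L^2(P^\pm\setminus\omega_n^\pm)}\to0$ for rigid motions $a_n^\pm$ and sets $\omega_n^\pm$ with $|\omega_n^\pm|\le\sigma/8$.
\end{itemize}
Then $\nabla a_n^+-\nabla a_n^-\to0$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence, and we may assume $a_n^-=\id$. By Chebyshev's inequality, we can shrink $F_n$ so that $|F_n|\ge\sigma/2$ and the following holds, uniformly for the fibers over $F_n$. Each of them meets $\omega_n^\pm$ in length at most $1$. Moreover, the integrals along the fiber of $f_{u_n}^2$ and of $|u_n-a_n^\pm|^2\chi_{P^\pm\setminus\omega_n^\pm}$ tend to zero.

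On these fibers $u_n$ is bounded in $W^{1,2}$, so $|u_n|\le M_0$ there for some $M_0$. Consequently $(a_n^+)$ is bounded, and we may assume $a_n^+\to a^+$. We have to show that $a^+=\id$.

By the coarea formula there is $M_n\in(M_0,M_0+1)$ such that the sets $\{|u_n|>M_n\}$ have bounded perimeter. Redefine $u_n=\id$ on these sets. This does not affect the fibers over $F_n$ and does not increase $f_{u_n}$. By Ambrosio's theorem, we may now assume that $u_n\to u\in SBV^2(P;\R^3)$ in $L^1$ and a.e.

Quasiconvex integrals are lower semicontinuous along such sequences \cite[Theorem 5.29]{AFP}. The quasiconvex envelope of $\dist^2(\cdot,SO(3))$ vanishes only on $SO(3)$, by geometric rigidity. Hence $\nabla u\in SO(3)$ a.e. By piecewise rigidity, $u=\sum_ja_j\chi_{U_j}$ for a Caccioppoli partition $(U_j)$ and distinct rigid motions $a_j$.

The set $F=\limsup_nF_n$ has positive measure. On a.e.\ fiber over $F$, a subsequence of $(u_n)$ converges uniformly to $u$. Thus $u$ is continuous on the fiber, and it equals each of $\id$ and $a^+$ on a subset of positive length.

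Two distinct rigid motions agree at most on a straight line. So a.e.\ fiber avoids all points at which two distinct members of the countable family $\{\id,a^+,a_1,a_2,\dots\}$ agree. Furthermore, a.e.\ fiber passes from one $U_j$ to another only finitely many times. On a fiber with both properties, each passage produces a jump of $u$. Hence a.e.\ fiber over $F$ lies in a single $U_j$, and $\id=a_j=a^+$.
\end{proof}

\begin{lemma}[Surface energy of rods]\label{rod}
If $k=1$, then
\[
\liminf_{h\to0}h^{-2}\int_{\Gamma_h}\vartheta\,|\nu_1|\,d\Ha^2\ge\int_{\Gamma_0}\vartheta\,d\Ha^0.
\]
\end{lemma}

\begin{proof}
We represent $D$ by a finite union of intervals. Choose $\delta>0$ so that the intervals $I_t=(t-2\delta,t+2\delta)$, $t\in\Gamma_0$, are disjoint and contained in $\Sigma$. Fix $t\in\Gamma_0$. Let $N_h(x'')$ be the number of points of $\Gamma_h$ on $I_t\times\{hx''\}$, counted with multiplicity. The contribution of $I_t\times hS$ to the left-hand side is $\int_SN_h\,dx''$. It therefore suffices to prove that $|\{N_h<\vartheta(t)\}|\to0$. We use the slicing properties in \cite[Theorems 3.108 and 4.35]{AFP}.

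Let $t\in\partial D$. If $N_h(x'')=0$, the slice of $V_h$ in $I_t$ is empty or full. Since $\chi_{V_h}\to\chi_{D\times S}$, the measure of such $x''$ tends to zero.

Now let $\vartheta(t)=2$, so that $I_t\cap D=\emptyset$. Suppose that $|\{N_h\le1\}|\ge2\sigma>0$ along a subsequence. Outside a set of vanishing measure, the slice of $V_h$ in $I_t$ has length less than $\delta$. If also $N_h(x'')\le1$, this slice is empty or adjacent to an endpoint of $I_t$, and there is no crack on the fiber. Thus, with $I=(t-\delta,t+\delta)$,
\begin{equation}\label{free}
y_h(\cdot,x'')\in W^{1,2}(I;\R^3)\quad\text{for all $x''$ in a set $F_h$ with }|F_h|\ge\sigma.
\end{equation}
By Chebyshev's inequality, we find $x_h''\in F_h$ such that $y_h(\cdot,x_h'')$ is bounded in $W^{1,2}(I)$ and converges to $y$ in $L^1(I)$. Hence $t\notin J_y$.

To treat $R$, perform the construction of Subsection \ref{constr} with $\eta$ so small that $|\omega_i|\le\sigma h^3/8$. Consider only indices with $q_i^*\subset I$. At most $C$ of them are not good, so there are at most $C$ gaps between successive good indices $i<j$, each with $j-i\le C$.

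Along any subsequence of gaps with $j-i=K$ constant, Lemma \ref{kink} applies to $x\mapsto h^{-1}v_h(hx+hie_1)$. Its hypotheses follow from \eqref{bound}, \eqref{free}, and \eqref{cell}. Therefore $|R_i-R_j|\to0$, uniformly over the gaps. Using \eqref{neigh} for neighboring good indices and $\sum_l\eps_l\le Ch^4$, we find for all good $i<j$
\[
|R_i-R_j|\le Ch^{-3/2}\sum_{\substack{i\le l\le j\\ l\text{ good}}}\eps_l^{1/2}+o(1)\le C\big(h(j-i+1)\big)^{1/2}+o(1).
\]
By \eqref{Rconv}, $R$ is H\"older continuous in $I$. Thus $t\notin J_y\cup J_R$, a contradiction.
\end{proof}

\begin{lemma}[Surface energy]\label{surf}
For $k\in\{1,2\}$,
\[
\liminf_{h\to0}h^{k-3}\int_{\Gamma_h}\vartheta\,\varphi(\nu)\,d\Ha^2\ge\int_{\Gamma_0}\vartheta\,\varphi_0(\nu)\,d\Ha^{k-1}.
\]
\end{lemma}

\begin{proof}
For $k=1$, use Lemma \ref{rod} and $\varphi(\nu)\ge\varphi_0(1)|\nu_1|$.

Let $k=2$, and define measures on $\Sigma$ by $\mu_h(Q)=h^{-1}\int_{\Gamma_h\cap(Q\times hS)}\vartheta\varphi(\nu)\,d\Ha^2$. We may assume that $\mu_h(\Sigma)$ converges to the lower limit and that $\mu_h\overset{*}{\rightharpoonup}\mu_0$. Let $\varphi_0^\circ$ be the dual norm of $\varphi_0$. For a unit vector $\xi\in\R^2$, put $c_\xi=1/\varphi_0^\circ(\xi)$. Then $c_\xi|\nu'\cdot\xi|\le\varphi(\nu)$ for all $\nu\in\R^3$. We claim that
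\begin{equation}\label{square}
\mu_0(\overline Q)\ge c_\xi\int_{\Gamma_0\cap Q}\vartheta\,|\nu\cdot\xi|\,d\Ha^1
\end{equation}
for every open square $Q\subset\subset\Sigma$ with a side parallel to $\xi$.

Lemma \ref{rod} involves neither $W$ nor $\varphi$. So we may rotate both the reference and the deformed configuration and assume that $\xi=e_1$ and $Q=I\times I'$. For $s\in I'$, consider the rods
\[
v_h^s(x)=v_h(x+se_2)-se_2\quad\text{on }I\times(-\tfrac h2,\tfrac h2)^2,
\]
with voids given by $E_h-se_2$. Their rescaled deformations are $y_h(x_1,s+hx_2,x_3)-se_2$. By continuity of translations in $L^1$ and $L^2$, along a subsequence these rods $\tau$-converge, for a.e.\ $s$, to the slices $(y(\cdot,s)-se_2,R(\cdot,s),D_s)$.

Let $e_h(s)$ be the left-hand side of \eqref{bound} for the rod at $s$. Let $n_h(s)$ and $n(s)$ be the two integral expressions in Lemma \ref{rod} for this rod and its limit. Fubini's theorem and slicing give
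\begin{gather*}
\int_{I'}e_h\,ds\le C,\qquad\limsup_{h\to0}c_\xi\int_{I'}n_h\,ds\le\mu_0(\overline Q),\\
\int_{I'}n\,ds=\int_{\Gamma_0\cap Q}\vartheta\,|\nu_1|\,d\Ha^1.
\end{gather*}
For $\lambda>0$ and a.e.\ $s$, we have $\liminf_h(n_h(s)+\lambda e_h(s))\ge n(s)$. Indeed, if the lower limit is finite, Lemma \ref{rod} applies along a subsequence realizing it. Fatou's lemma and $\lambda\to0$ prove \eqref{square}.

Any open subset of $\Sigma$ can be decomposed into such squares, taken from a dyadic grid whose lines are null for $\mu_0$ and for $\Ha^1|_{\Gamma_0}$. Hence $\mu_0\ge c_\xi\vartheta|\nu\cdot\xi|\,\Ha^1|_{\Gamma_0}$. Now take the supremum over a countable dense set of directions and use $\sup_\xi c_\xi|\nu\cdot\xi|=\varphi_0(\nu)$. Since $\lim_h\mu_h(\Sigma)\ge\mu_0(\Sigma)$, the proof is complete.
\end{proof}

Lemmas \ref{bulk} and \ref{surf} prove Theorem \ref{gamma}(i), because $W(\nabla v_h)=0$ a.e.\ in $E_h$.

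\section{The $\Gamma$-limsup inequality}\label{s6}

\begin{proof}[Proof of Theorem \ref{gamma}{\rm(ii)}]
The convergence $\tau$ is metrizable. By a diagonal argument, it suffices to prove the bound up to an error $C\delta$ for arbitrary $\delta>0$. Put $A_j=R^T\partial_jR$.

If $k=1$, we may also assume that $A_1$ is bounded. To see this, approximate $A_1$ in $L^2$ by bounded skew-symmetric fields on each interval of $\Sigma\setminus(\overline D\cup\Gamma_0)$. Then solve $R'=RA_1$ and $y'=Re_1$ there, with the original initial values. The solutions converge uniformly, and no new jump points arise.

\emph{Step 1: Corrector and tilt.} For $g\in C^1(\overline\Omega;\R^3)$ and an invertible matrix field $N$ on $\Sigma$, let
\[
G_N=\chi_{\Sigma\setminus D}\big(A_1N(0,x'')\,|\cdots|\,A_kN(0,x'')\,|\,\nabla''g\big)N^{-1}.
\]
A minimizer in the definition of $\Q_2$ can be chosen to depend linearly on $(A_1,\dots,A_k)$. By density of $C^1(\overline\Omega)$ in $L^2(\Sigma;W^{1,2}(S))$, we can fix $g$ such that $\frac12\int_\Omega\Q_3(G_{\Id})$ exceeds the first term of \eqref{limit} by at most $\delta$.

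Let $n(\nu)$ be the minimizer of least norm in the definition of $\varphi_0(\nu)$. The field $\nu\otimes n(\nu)$ is bounded and Borel on the Lebesgue null set $\Gamma_0$. By Lusin's theorem, there is $m\in C_c^1(\Sigma;\R^{k\times(3-k)})$, with $\|m\|_\infty\le C(\varphi)$ and $|\supp m|$ as small as we like, such that
\[
\int_{\Gamma_0}\vartheta\,\varphi(\nu,m^T\nu)\,d\Ha^{k-1}\le\int_{\Gamma_0}\vartheta\,\varphi_0(\nu)\,d\Ha^{k-1}+\delta.
\]
Set $N=\left(\begin{smallmatrix}\Id&-m\\0&\Id\end{smallmatrix}\right)$. We take $|\supp m|$ so small that $\int_\Omega\Q_3(G_N)\le\int_\Omega\Q_3(G_{\Id})+\delta$.

\emph{Step 2: A recovery sequence in $\A_h$.} For small $h$, the map $\Psi(p)=(p'-m(p')p'',p'')$ is a diffeomorphism of $\Omega_h$, and $\nabla\Psi=N+O(h)$. For $x\in\Omega$ and $p=(x',hx'')$, define
\[
v_h(\Psi(p))=y(x')+R(x')\big(\Psi(p)-(x',0)\big)+h^2\chi_{\Sigma\setminus D}(x')R(x')g(x),
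\]
and let $E_h=\Psi(D\times hS)$. Then $(v_h,E_h)\in\A_h$, and the pair lies in $\A_h^{\rm crack}$ if $D=\emptyset$.

Differentiating, and using $\partial_jy=Re_j$ and $\Psi(p)-(x',0)=hN(0,x'')$, we get
\[
R^T\nabla v_h(\Psi(p))=\Id+hG_h(x),\qquad|G_h-G_N|\le Ch(1+|\nabla R|).
\]
As $\Psi$ displaces points by $O(h)$ and $\det\nabla\Psi\to1$ uniformly, we have $(v_h,E_h)\overset{\tau}{\to}(y,R,D)$. By Taylor's formula and dominated convergence, the elastic energy tends to $\frac12\int_\Omega\Q_3(G_N)$. Here we use the boundedness of $G_h$ if $k=1$, and \eqref{growth} if $k=2$.

Moreover, $\Gamma(v_h,E_h)\subset\Psi(\Gamma_0\times hS)$ up to a null set, with corresponding multiplicities. By the area formula, the surface energy is at most
\[
h^{k-3}\int_{\Gamma_0\times hS}\vartheta\,\varphi\big((\cof\nabla\Psi)(\nu,0)\big)\,d\Ha^2\longrightarrow\int_{\Gamma_0}\vartheta\,\varphi(\nu,m^T\nu)\,d\Ha^{k-1}.
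\]
Altogether, $\limsup_h\E^h(v_h,E_h)\le\E^0(y,R,D)+3\delta$.

\emph{Step 3: Opening the cracks for $k=1$.} Take $D$ to be a finite union of open intervals. For each $t\in\Gamma_0\setminus\partial D$, add $\Psi((t-h,t+h)\times hS)$ to $E_h$ and set $v_h=\id$ there. The new pair lies in $\A_h^{\rm void}$. Its interfaces are planar, because $\Psi$ is affine on each cross section. The elastic energy does not increase, and the two new interfaces near $t$ contribute $2\varphi(1,m(t)^T)+o(1)$. So the bound and the convergence persist.

\emph{Step 4: Opening the cracks for $k=2$.} Fix $h$ and write $(v,E)$ for the pair from Step 2. We use the relaxation theorem of \cite{BCS}. For each $\lambda>0$, it states that
\[
\lambda\int_{\Omega_h\setminus E}|\nabla v|^2\,dx+\int_{\Gamma(v,E)}\vartheta\,\varphi(\nu)\,d\Ha^2
\]
is the $L^1\times L^1$ lower semicontinuous envelope of the same expression on pairs of a map in $W^{1,2}(\Omega_h;\R^3)$ and a Lipschitz set. Let $(u_n,F_n)$ be a sequence of such pairs that attains the envelope at $(v,E)$ for $\lambda=1$. By strict approximation of sets of finite perimeter, we may take $F_n$ smooth.

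The lower bounds for $\lambda\to0$ and $\lambda\to\infty$ show that the two terms converge separately. Together with Ambrosio's theorem for $\chi_{\Omega_h\setminus F_n}u_n$, this yields
\[
\chi_{\Omega_h\setminus F_n}\nabla u_n\to\chi_{\Omega_h\setminus E}\nabla v\quad\text{strongly in }L^2.
\]
Redefine $u_n=\id$ on $F_n$. Then $(u_n,F_n)\in\A_h^{\rm void}$, and $\E^h(u_n,F_n)\to\E^h(v,E)$ by \eqref{growth}. Choosing $n=n(h)$ large enough finishes the proof.
\end{proof}

It remains to justify Remark \ref{rem}(i). The constraint $\|y_h\|_\infty\le M$ passes to the limit, so only the upper bound needs attention. If $k=1$ and $\|y\|_\infty<M$, the sequences above satisfy the constraint for small $h$.

If $\|y\|_\infty=M$, we use the dilation from \cite[Section 6]{FKZ23}. Continue $R$ and $\chi_D$ constantly and $y$ affinely beyond $L$. For $\lambda<1$, consider $(\lambda y(\cdot/\lambda),R(\cdot/\lambda),\lambda D)$ on $(0,L)$. These triples belong to $\A$, and their deformations are bounded by $\lambda M+(1-\lambda)L<M$. They converge to $(y,R,D)$ together with their energies as $\lambda\to1$, and a diagonal argument concludes.

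\end{document}
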